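\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Sh}{\mathbf{S}}\newcommand{\PP}{\mathbf P}\newcommand{\XX}{\mathfrak X}
\newcommand{\CS}{\mathcal S}\newcommand{\CT}{\mathcal T}
\newcommand{\fl}{\mathfrak l}\newcommand{\fu}{\mathfrak u}\newcommand{\fv}{\mathfrak v}\newcommand{\fq}{\mathfrak q}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Spectral expansions of the Shalika and linear periods on $\GL_{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
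We decompose the Shalika period of an arbitrary Schwartz function on $\GL_{2n}(F)\backslash\GL_{2n}(\A_F)$ along the automorphic spectrum, with no restriction on the cuspidal data. The support and the density are explicit. We deduce the spectral expansion of the linear period over $\GL_p\times\GL_q$ when the twisting character has large real part. For $p=q$ we continue it to every twist, including the central one. The same method decomposes the period over $\GL_n(E)$ for a quadratic extension $E/F$. Along the way we regularize the Shalika period and show that it is nonzero on a Speh representation exactly when the underlying cuspidal representation is symplectic.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field with adele ring $\A$, and write $[G]=G(F)\backslash G(\A)$. For reductive groups $G'\subset G$, integration over $[G']$ is a linear form on the Schwartz space $\CS([G])$. Applied to an automorphic kernel, it produces the theta series of $G/G'$. One wants to decompose this linear form along the automorphic spectrum. This problem motivates the study of distinguished representations, and it is the first step towards the fine spectral side of a relative trace formula.

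Chaudouard \cite{Ch} solved the problem for $\GL_n(E)/\GL_n(F)$, building on Jacquet, Lapid and Rogawski \cite{JLR}. Boisseau \cite{Bo} solved it for the Rankin--Selberg period. For the linear period over $\GL_n\times\GL_n\subset\GL_{2n}$ and the related Shalika period, the cuspidal part is due to Friedberg and Jacquet \cite{FJ} and to Jacquet and Shalika \cite{JS2}. Yang \cite{Ya}, whose paper is our starting point, studied regularized linear periods on the residual spectrum with the decomposition of the theta series in view. Truncated linear periods of certain cuspidal Eisenstein series appear in \cite{MOY}, and Bump--Friedberg periods for regular cuspidal data in \cite{Li}. Chaudouard and Li \cite{CL} constructed a Guo--Jacquet trace formula whose spectral side is indexed by cuspidal data. Here we treat the whole spectrum.

Write $G_m=\GL_m$, $|g|=|\det g|$ and $\pi[z]=\pi\otimes|\cdot|^z$. Discrete automorphic representations are taken to be trivial on the positive scalars. By \cite{MW} they are the Speh representations $\Sp(\sigma,d)$ with $\sigma$ cuspidal. Call $\sigma$ \emph{symplectic} if its partial exterior square $L$-function has a pole at $1$. Fix a nontrivial character $\psi$ of $F\backslash\A$. The Shalika period of $f\in\CS([G_{2n}])$ is
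\[
\Sh(f)=\int_{[G_n]}\int_{[M_n]}f\left(\begin{pmatrix}1&X\\&1\end{pmatrix}\begin{pmatrix}h&\\&h\end{pmatrix}\right)\psi(-\tr X)\,dX\,dh .
\]
We write $\Sh^1$ for the same integral restricted to $|h|=1$.

Let $\XX_n$ be the set of tuples $(\rho_1,\dots,\rho_a;\pi_1,\dots,\pi_b;z_1,\dots,z_b)$ in which the $\rho_i=\Sp(\sigma_i,d_i)$ are pairwise distinct with $\sigma_i$ symplectic, the $\pi_j$ are discrete, $z_j\in i\R$, and
\[
\Pi=\rho_1\times\dots\times\rho_a\times\pi_1[z_1]\times\pi_1^\vee[-z_1]\times\dots\times\pi_b[z_b]\times\pi_b^\vee[-z_b]
\]
is a representation of $G_{2n}(\A)$. We denote the tuple by $\Pi$ as well. The set $\XX_0$ is a point. We give $\XX_n$ the counting measure in the $\rho_i$ and $\pi_j$, multiplied by
\[
\frac1{2^a\,a!\;2^b\,b!}\prod_{j=1}^b\frac{|dz_j|}{2\pi}.
\]
Let $f_\Pi\in\Pi$ be the component of $f$ in the Langlands decomposition. In \eqref{eq:JPi} we define a Shalika functional $J_\Pi$ on $\Pi$. It is induced from the periods $\Sh^1$ of the $\rho_i$ and from Jacquet integrals whose unramified factors are $L(2z_j,\pi_j,\wedge^2)/L(1+2z_j,\pi_j,\Sym^2)$.

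\begin{thm}\label{thm:1}
For every $f\in\CS([G_{2n}])$,
\[
\Sh(f)=\int_{\XX_n}J_\Pi(f_\Pi)\,d\Pi,
\]
and the integral converges absolutely. For almost every $\Pi\in\XX_n$, the linear form $f\mapsto J_\Pi(f_\Pi)$ is nonzero.
\end{thm}

Taking for $f$ a Whittaker coefficient of an automorphic kernel gives, for every test function, the spectral expansion of the $\GL_{2n}$ side of the Friedberg--Jacquet trace formula considered in \cite{MaW}. The description of the support uses the following result, whose case $d=1$ is \cite{JS2}.

\begin{thm}\label{thm:2}
On a discrete representation $\Sp(\sigma,d)$ of $G_{2n}(\A)$, the outer integral defining $\Sh^1$ converges absolutely. The resulting linear form is nonzero if and only if $\sigma$ is symplectic.
\end{thm}

We turn to linear periods. Let $\chi$ be a Hecke character trivial on the positive scalars. For $f\in\CS([G_{p+q}])$ consider the entire function
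\[
\PP(f,\chi,s)=\int_{[G_p]\times[G_q]}f(\diag(g_1,g_2))\,\chi\Big(\frac{\det g_1}{\det g_2}\Big)|g_1|^s|g_2|^{-s}\,dg_1dg_2 .
\]
Let $\Pi\in\XX_r$ with $k=p-r\geq0$ and $l=q-r\geq0$. In \eqref{eq:PPi} we define a linear form $\PP_\Pi(\cdot,\chi,s)$ from the Friedberg--Jacquet integral for $L(s+\frac{1+k+l}2,\Pi\otimes\chi)$. It has the same equivariance as $\PP$, and it factors through
\begin{equation}\label{eq:ind}
(\chi^{-1}\circ{\det}_k)[-s-\tfrac l2]\times\Pi\times(\chi\circ{\det}_l)[s+\tfrac k2].
\end{equation}

\begin{thm}\label{thm:3}
There is $c_0$ such that, for all $f\in\CS([G_{p+q}])$ and $\Re s>c_0$,
\[
\PP(f,\chi,s)=\sum_{r=0}^{\min(p,q)}\int_{\XX_r}\PP_\Pi(f,\chi,s)\,d\Pi,
\]
and the integrals converge absolutely.
\end{thm}

Now let $p=q=n$. For almost every $\Pi\in\XX_n$, the quotient $\PP_\Pi(f,\chi,s)/L(s+\frac12,\Pi\otimes\chi)$ is entire, and at each $s$ it is nonzero for some $f$. Let $\PP^\flat_\Pi$ be $\PP_\Pi$ minus its principal parts at its finitely many poles. Put $f'=R\left(\begin{smallmatrix}&1\\1&\end{smallmatrix}\right)f$, where $R$ is right translation. Call $f$ \emph{$\chi$-regular} if it is orthogonal to all automorphic forms whose cuspidal support contains a character $\chi^{\pm1}[z]$ of $G_1$. This condition allows arbitrary repetitions in the cuspidal support.

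\begin{thm}\label{thm:4}
Let $p=q=n$, $f\in\CS([G_{2n}])$ and $s\in\C$. All integrals below converge absolutely.

\textup{(i)} If $f$ is $\chi$-regular, then $\PP(f,\chi,s)=\int_{\XX_n}\PP_\Pi(f,\chi,s)\,d\Pi$.

\textup{(ii)} For arbitrary $f$, and $c>\max(c_0,|\Re s|)$,
\begin{multline*}
\PP(f,\chi,s)=\int_{\XX_n}\PP^\flat_\Pi(f,\chi,s)\,d\Pi\\
+\sum_{r<n}\int_{\XX_r}\int_{\Re u=c}\Big(\frac{\PP_\Pi(f,\chi,u)}{u-s}+\frac{\PP_\Pi(f',\chi^{-1},u)}{u+s}\Big)\frac{du}{2\pi i}\,d\Pi .
\end{multline*}

\textup{(iii)} Let $v$ be a finite place at which $f$ and $\chi$ are unramified. Let $h_s$ be the spherical Hecke operator at $v$ with Satake transform
\[
\Delta(\Pi,s)=L(\tfrac12+s,\Pi_v\otimes\chi_v)^{-1}L(\tfrac12-s,\Pi_v\otimes\chi_v^{-1})^{-1}.
\]
Then $\PP(R(h_s)f,\chi,s)=\int_{\XX_n}\Delta(\Pi,s)\PP_\Pi(f,\chi,s)\,d\Pi$.
\end{thm}

So the $\chi$-regular spectrum of the central linear period consists, up to a null set, of the $\Pi\in\XX_n$ with $\chi$-regular support and $L(\frac12,\Pi\otimes\chi)\neq0$. For discrete $\Pi$, compare \cite[Theorem 1.2]{Ya}. One limitation should be noted. When $f$ is not $\chi$-regular, formula (ii) is exact, but its terms are not individually equivariant. We do not move the remaining contours.

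Our route to Theorem \ref{thm:1}, through Maass--Selberg relations and a limit in the truncation parameter, is that of \cite{Ch}. We rely on the bounds for discrete Eisenstein series proved there. The Shalika group is not reductive, so the truncations of \cite{JLR,Zy} do not apply. We replace constant terms by certain noncompact unipotent integrals, which we control by root exchange in the style of \cite{JS2,GRS}. The linear period has infinite volume, and we do not truncate it. Instead we unfold it to Shalika periods as in \cite{FJ}, keeping the degenerate terms as \cite{Bo} does for the Rankin--Selberg period.

Section 2 fixes notation, and Section 3 regularizes the Shalika period. Section 4 contains the local computations, and Section 5 the periods of Eisenstein series. We prove Theorem \ref{thm:2} in Section 6, Theorem \ref{thm:1} in Section 7, and Theorems \ref{thm:3} and \ref{thm:4} in Section 8. Section 9 treats the period over $\GL_n(E)$.

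\section{Notation and preliminaries}

\subsection{Measures and function spaces}
The group $F^\times\backslash\A^1$, the standard maximal compact subgroup $K_m\subset G_m(\A)$, and $[U]$ for unipotent $U$ all have volume one. The quotient $G_m(\A)/G_m(\A)^1$ has the measure $d\log|g|$. This fixes the measure on $\A^\times$, and the Iwasawa decomposition then fixes it on $G_m(\A)$.

Let $\|\cdot\|$ be a height on $G(\A)$, and $\|g\|_{[G]}=\inf_{\gamma\in G(F)}\|\gamma g\|$. For $N\in\R$, let $\CT_N$ be the space of smooth functions on $[G]$ all of whose right derivatives are $O(\|g\|_{[G]}^N)$. Thus $\CS([G])=\bigcap_N\CT_N$. Every smooth function has a \emph{level} $M\geq1$: it is fixed by the principal congruence subgroup modulo $M$.

For $N\geq0$ we write $\nu(\varphi)$ for any expression $M^C\sum_D\sup_g\|g\|^{-N}|R(D)\varphi(g)|$, where $D$ runs over a finite subset of the enveloping algebra. Note that $\nu(R(y)\varphi)\ll\|y\|^{C'}\nu'(\varphi)$ for suitable $C'$ and $\nu'$. We use the same notation for functions on $U_P(\A)M_P(F)\backslash G(\A)$.

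\subsection{Eisenstein series}
Let $\pi=(\pi_1,\dots,\pi_k)$, where $\pi_i=\Sp(\sigma_i,d_i)$ is a representation of $G_{n_i}(\A)$. Let $P$ be the standard parabolic subgroup of type $(n_i)$. For $\lambda\in\C^k$ we consider smooth vectors $\phi\in\pi_1[\lambda_1]\times\dots\times\pi_k[\lambda_k]$, identified for different $\lambda$ by restriction to the maximal compact subgroup. The Eisenstein series $E(\phi,\lambda)$ and the intertwining operators $M(w,\lambda)$ are meromorphic families of continuous maps, holomorphic at imaginary $\lambda$ \cite{BL,La}.

Define $f_{\pi,\lambda}$ by $\langle f_{\pi,\lambda},\phi\rangle=\int_{[G]}f\,\overline{E(\phi,-\bar\lambda)}$. Then $M(w,\lambda)f_{\pi,\lambda}=f_{w\pi,w\lambda}$, and the Langlands decomposition reads
\begin{equation}\label{eq:Langlands}
f=\sum_k\frac1{k!}\sum_\pi\int_{(i\R)^k}E(f_{\pi,\lambda},\lambda)\prod_i\frac{|d\lambda_i|}{2\pi}.
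\end{equation}
Integration over the positive scalars restricts $\lambda$ to $V_\pi=\{\sum n_i\lambda_i=0\}$. From now on $\lambda\in V_\pi$ unless stated otherwise. We use three known facts.

\medskip
\noindent\textbf{(E1)} (\cite{BL,MW}; see \cite[Section 6]{Ya}.) For a standard parabolic subgroup $P'$,
\[
E(\phi,\lambda)_{P'}=\sum_wE^{P'}(M(w,\lambda)\phi_{P_w},w\lambda).
\]
A nonzero term is obtained by cutting each sequence $\frac{1-d_i}2,\dots,\frac{d_i-1}2$ into consecutive, possibly empty, pieces, one for each block $j$ of $P'$. A piece of length $d_{ij}$ and mean $\nu_{ij}$ gives the representation $\Sp(\sigma_i,d_{ij})[\lambda_i+\nu_{ij}]$, say of $G_{n_{ij}}(\A)$. On the $j$-th block, the term is an Eisenstein series induced from these representations. We call the term \emph{uncut} if each $\pi_i$ has only one nonempty piece.

\medskip
\noindent\textbf{(E2)} If $\lambda$ is imaginary, and $\pi_i=\pi_j$ and $\lambda_i=\lambda_j$ for some $i\ne j$, then $E(\cdot,\lambda)=0$, and so $f_{\pi,\lambda}=0$. For $k=2$ this is proved in \cite{GS}. It means that the intertwining operator is $-1$, so the general case follows from the functional equations.

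\medskip
\noindent\textbf{(E3)} There are $l,N,N_0>0$ with the following property. For $f\in\CT_{-N_0}$ and $q>0$ there is $c>0$ such that $\lambda\mapsto E(f_{\pi,\lambda},\lambda)\in\CT_N$ is holomorphic on
\[
\Omega_\pi=\{\lambda:\|\Re\lambda\|<c(1+\Lambda_\pi+\|\operatorname{Im}\lambda\|)^{-l}\}.
\]
Each of its seminorms is $O((1+\Lambda_\pi+\|\lambda\|)^{-q})$ there, uniformly in $\pi$. Here $\Lambda_\pi$ measures the archimedean size of $\pi$, as in \cite{Ch}.

Indeed, \cite[Theorem 3.9.2.1]{Ch} gives this decay, with a factor $\|x\|^N$, for the sum $\sum_\phi|E(x,I(\lambda,h)\phi,\lambda)|^2$ over an orthonormal basis, where $h$ is a test function. By Dixmier--Malliavin, $f$ is a finite sum of functions $R(h_1*h_2)f_1$, and Cauchy--Schwarz gives (E3). For a fixed level, $\sum_\pi(1+\Lambda_\pi)^{-q}$ is finite when $q$ is large \cite{Mu}. Hence \eqref{eq:Langlands}, integrated over the positive scalars, converges absolutely in $\CT_N$.

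\section{Regularization of the Shalika period}

In Sections 3--7, $G=G_{2n}$ and we permute the basis so that $M_{2n}=M_n\otimes M_2$ consists of $n\times n$ matrices with entries in $M_2$. Put
\[
\iota(g_1,g_2)=g_1\otimes E_{11}+g_2\otimes E_{22},\qquad n(X)=1+X\otimes E_{12}.
\]
Let $H=G_n$, embedded by $h\mapsto\iota(h,h)$. The Shalika group is $S=H\,n(M_n)$, with the character $hn(X)\mapsto\psi(\tr X)$.

A standard parabolic subgroup $Q=LU$ of $H$ of type $(m_j)$ determines the standard parabolic subgroup $\tilde Q=\tilde L\tilde U$ of $G$ of type $(2m_j)$. Write $M_n=\bar\fu\oplus\fq$ and $\fq=\fl\oplus\fu$. For $\varphi$ of uniform moderate growth, set
\begin{equation}\label{eq:family}
W_Q(g)=\int_{[\fl]}\varphi_{\tilde Q}(n(X)g)\psi(-\tr X)\,dX,\qquad
\varphi^{[Q]}(g)=\int_{\bar\fu(\A)}W_Q(n(Y)g)\,dY .
\end{equation}
Thus $\Sh^1(\varphi)=\int_{[H]^1}\varphi^{[H]}$ when this converges.

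\subsection{Asymptotics of the Shalika coefficient}

\begin{lem}\label{lem:root}
Let $W$ be a smooth function on $G(\A)$ of level $M$, with values in a Banach space. Suppose that
\[
W(\iota(u,1)n(X)g)=\psi(\tr X)W(g),\qquad u\in U(\A),\ X\in\fq(\A),
\]
and that $\|R(D)W(g)\|\leq C_D\|g\|^A$ for all $D$. Then $Y\mapsto W(n(Y))$ is a Schwartz function on $\bar\fu(\A)$, and its $L^1$-norm is $O(M^C\sum_DC_D)$. Here $C$ and the finite set of $D$ depend only on $A$. At a finite place where $W$ and $\psi$ are unramified, this function is supported on integral $Y$.
\end{lem}

\begin{proof}
Let $Z\in\fu(\A)$ be supported in the block $(i,j)$, $i<j$. Since $n(Y)\iota(1-Z,1)=\iota(1-Z,1)n(Y+ZY)$, we have
\[
W(n(Y)\iota(1-Z,1))=\psi(\tr ZY_{ji})\,W(n(Y)n(Y')),
\]
where $Y'$ has the blocks $ZY_{jk}$ in the positions $(i,k)$, $k<i$.

We argue by induction on the column $i$. Take $Z$ at the finite places, so small that $\iota(1-Z,1)$ and $n(Y')$ fix $W$. Then on the support of $W(n(Y))$ the denominator of $Y_{ji}$ is bounded by a constant times a power of $M$, and $Y_{ji}$ is integral at unramified places.

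Next differentiate in $Z$ at the archimedean places. This expresses each real coordinate of $Y_{ji}$ times $W(n(Y))$ through right derivatives of $W$, multiplied by coordinates of earlier columns. Hence any polynomial in $Y_\infty$ times $W(n(Y))$ equals $R(D)W(n(Y))$ for some $D$. The lemma follows.
\end{proof}

So \eqref{eq:family} converges. It is the integral of $W_Q(n(X)g)\psi(-\tr X)$ over $M_n(\A)/\fq(\A)$. Therefore $\varphi^{[Q]}$ is left $U(\A)L(F)$-invariant, and
\begin{equation}\label{eq:equiv}
\varphi^{[Q]}(n(X)g)=\psi(\tr X)\varphi^{[Q]}(g),\qquad X\in M_n(\A).
\end{equation}

Let $A_Q$ be the group of positive scalars of the blocks of $L$, and $A_0$ that of the diagonal torus. We say that $\varphi_{\tilde Q}$ has \emph{exponent} $\mu=(\mu_j)$ if it transforms under $A_Q$ by $\delta_{\tilde Q}^{1/2}(a)\prod|a_j|^{\mu_j}$. We have $\delta_{\tilde Q}^{1/2}=\delta_Q^2$ on $A_Q$, and conjugating $Y$ contributes $\delta_Q^{-1}$. In this case, therefore,
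\begin{equation}\label{eq:hom}
\varphi^{[Q]}(ag)=\delta_Q(a)\prod_j|a_j|^{\mu_j}\,\varphi^{[Q]}(g),\qquad a\in A_Q .
\end{equation}

\begin{lem}\label{lem:approx}
Let $Q\subset Q'$ differ by one simple root $\alpha$. Let $\omega$ range over a compact subset of $H(\A)$. Let $a$ range over a subset of $A_0$ on which the simple roots of $L'$ are bounded away from zero. Then, for every $m$,
\[
|\varphi^{[Q']}(a\omega)-\varphi^{[Q]}(a\omega)|\ll\nu(\varphi)\|a\|^C\alpha(a)^{-m},
\]
with $C$ independent of $m$.
\end{lem}

\begin{proof}
We may absorb $\omega$ in $\varphi$. Put $\fv=\fu\cap\fl'$ and $y(Z)=\iota(1+Z,1)$ for $Z\in\fv$. Define
\[
W^\flat(g)=\int_{[\fl+\fv]}\varphi_{\tilde Q'}(n(X)g)\psi(-\tr X)\,dX,\qquad W_0(g)=\int_{[\fv]}W^\flat(y(Z)g)\,dZ .
\]
For $\xi\in\bar\fv(F)$ we have $y(Z)n(\xi)=n(\xi+Z\xi)y(Z)$. Hence
\[
W_0(n(\xi)g)=\int_{[\fv]}\psi(\tr Z\xi)W^\flat(y(Z)g)\,dZ .
\]
Fourier inversion gives $W^\flat(g)=\sum_\xi W_0(n(\xi)g)$, and so $W_{Q'}(g)=\int_{\bar\fv(\A)}W_0(n(Y)g)\,dY$. Both $W_0$ and $W_Q$ satisfy the hypothesis of Lemma \ref{lem:root} for $Q$, as do their left translates by $a$. We obtain
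\[
\varphi^{[Q']}(a)-\varphi^{[Q]}(a)=\delta_Q(a)^{-1}\int_{\bar\fu(\A)}(W_0-W_Q)(a\,n(Y))\,dY .
\]

Now $(W_0-W_Q)(ag)$ is an average of $(\varphi_{\tilde Q'}-\varphi_{\tilde Q})(xag)$, against a unitary character, over a fixed compact set of $x$ normalizing $\fv\otimes M_2$. The function $Z\mapsto\varphi_{\tilde Q'}((1+Z)xag)$ on the compact abelian group $[\fv\otimes M_2]$ has mean $\varphi_{\tilde Q}(xag)$. The map $\mathrm{Ad}(a^{-1})$ has norm $O(\alpha(a)^{-1})$ on $\fv\otimes M_2$. So the derivatives of order $m$ of this function are $O(\nu(\varphi)\|a\|^N\alpha(a)^{-m}\|g\|^{C_m})$, and the same bound holds for its distance from its mean. Apply this to the derivatives of $\varphi$ as well, and use Lemma \ref{lem:root}.
\end{proof}

\subsection{Truncation}
For the group $H$ we use Arthur's notation $H_0$, $\tau_Q$, $\hat\tau_Q$, $\sigma_1^2$, $\mathsf F^Q(\cdot,T)$, $\Gamma_Q$, $\theta_Q$, $\hat\theta_Q$ from \cite{A1,A2}, and put $\varepsilon_Q^{Q'}=(-1)^{\dim\mathfrak a_Q^{Q'}}$. With our measures, $\theta_Q(\mu)=\prod_j(\mu_j-\mu_{j+1})$. For $T$ sufficiently positive, define
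\begin{align*}
\Lambda^{T,Q'}\varphi(h)&=\sum_{Q\subset Q'}\varepsilon_Q^{Q'}\sum_{\gamma\in Q(F)\backslash Q'(F)}\hat\tau_Q^{Q'}(H_0(\gamma h)-T)\,\varphi^{[Q]}(\gamma h),\\
I^T_{Q'}(\varphi)&=\int_{K_n}\int_{[L']^1}\Lambda^{T,Q'}\varphi(mk)\,dm\,dk .
\end{align*}
These make sense for $\varphi$ on $\tilde U'(\A)\tilde L'(F)\backslash G(\A)$. We drop $Q'$ when $Q'=H$.

\begin{prop}\label{prop:trunc}
The integral $I_{Q'}^T(\varphi)$ converges absolutely and is $O(\nu(\varphi))$, locally uniformly in $T$. If $\varphi^{[H]}$ is integrable on $[H]^1$, then $I^T(\varphi)\to\Sh^1(\varphi)$ as $T\to\infty$ along a ray inside the positive chamber.
\end{prop}

\begin{proof}
We take $Q'=H$, the general case being identical. The partition of \cite[Section 6]{A1} uses only the left $Q(F)$-invariance of $\varphi^{[Q]}$. It writes $\Lambda^T\varphi(h)$ as the sum over $Q_1\subset Q_2$ and $\gamma\in Q_1(F)\backslash H(F)$ of
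\[
\mathsf F^{Q_1}(\gamma h,T)\,\sigma_1^2(H_0(\gamma h)-T)\sum_{Q_1\subset Q\subset Q_2}\varepsilon_Q^H\varphi^{[Q]}(\gamma h).
\]
The terms with $Q_1=Q_2$ vanish, except for the compactly supported term $\mathsf F^H(h,T)\varphi^{[H]}(h)$.

Let $Q_1\ne Q_2$. By \cite[Corollary 6.2 and Section 7]{A1}, a point in the support has the form $a\omega$ modulo $Q_1(F)U_2(\A)$, with $\omega$ in a fixed compact set and the simple roots of $L_2$ bounded away from zero at $a$. The simple roots of $L_2$ that are not roots of $L_1$ are at least as large at $H_0(a)$ as at $T$. If $\alpha$ is the largest of them at $a$, then $\|H_0(a)\|\ll\|T\|+\log\alpha(a)$.

Group the $Q$ in pairs differing by $\alpha$, and apply Lemma \ref{lem:approx}. The term then has $L^1$-norm $O(\nu(\varphi))$, and this norm tends to zero along the ray.
\end{proof}

\subsection{Periods of truncated automorphic forms}
Let $\varphi$ be an automorphic form on $\tilde U'(\A)\tilde L'(F)\backslash G(\A)$ that is an eigenfunction of $A_{Q'}$. Call it \emph{regular} if, for every $Q\subset Q'$, the constant term $\varphi_{\tilde Q}$ is a sum of forms $\varphi_{Q,\mu}$ of exponent $\mu$ with $\theta_Q^{Q'}(\mu)\neq0$. Applying this to the maximal proper parabolic subgroups of $Q''$, one sees that also $\hat\theta_Q^{Q''}(\mu)\ne0$ for $Q\subset Q''\subset Q'$.

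\begin{prop}\label{prop:MS}
If $\varphi$ is regular, then $I_{Q'}^T(\varphi)$ is a linear combination of exponentials in $T$. Denote its constant coefficient by $\Sh^*_{Q'}(\varphi)$. If $\varphi$ is a regular form on $A_H\backslash[G]$, then
\begin{equation}\label{eq:MS}
I^T(\varphi)=\sum_Q\sum_\mu\Sh^*_Q(\varphi_{Q,\mu})\frac{e^{\langle\mu,T\rangle}}{\theta_Q(\mu)}.
\end{equation}
\end{prop}

\begin{proof}
The identity defining $\Gamma$ in \cite[Section 2]{A2}, the Iwasawa decomposition and \eqref{eq:hom} give
\[
I_{Q'}^{T+T'}(\varphi)=\sum_{Q\subset Q'}\sum_\mu I_Q^T(\varphi_{Q,\mu})e^{\langle\mu,T_Q^{Q'}\rangle}\int_{\mathfrak a_Q^{Q'}}\Gamma_Q^{Q'}(X,T')e^{\langle\mu,X\rangle}dX .
\]
By \cite[Lemma 2.2]{A2} the last integral equals
\[
\sum_{Q\subset Q''\subset Q'}\varepsilon_Q^{Q''}\,\hat\theta_Q^{Q''}(\mu)^{-1}\theta_{Q''}^{Q'}(\mu)^{-1}e^{\langle\mu,(T')_{Q''}^{Q'}\rangle}.
\]
Only the terms with $Q''=Q'$ are constant in $T'$. Hence
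\begin{equation}\label{eq:reg}
\Sh^*_{Q'}(\varphi)=\sum_{Q\subset Q'}\sum_\mu\varepsilon_Q^{Q'}I_Q^T(\varphi_{Q,\mu})\,e^{\langle\mu,T_Q^{Q'}\rangle}\,\hat\theta_Q^{Q'}(\mu)^{-1}.
\end{equation}
Now take $Q'=H$, collect the terms with a given $Q''$, and apply \eqref{eq:reg} to $Q''$.
\end{proof}

By \eqref{eq:reg}, $\Sh^*_Q$ is meromorphic on meromorphic families of generically regular forms.

Let $\ell$ be a continuous linear form on a representation of $\tilde L(\A)$ that transforms under $n(\fl(\A))$ by $\psi\circ\tr$. For $\phi$ in the induced representation, put
\begin{equation}\label{eq:indfun}
\ell^G(\phi)=\int_{K_n}\int_{\bar\fu(\A)}\ell(\phi(n(Y)k))\,dY\,dk .
\end{equation}
This converges by Lemma \ref{lem:root}, locally uniformly in holomorphic families. If $\ell$ is a Shalika functional on each block, then $\ell^G$ is a Shalika functional, by the computation that gave \eqref{eq:equiv} and \eqref{eq:hom}. The local heredity of Shalika functionals is in \cite{Ma}.

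\begin{lem}\label{lem:props}
\textup{(i)} On regular forms on $A_H\backslash[G]$, the form $\Sh^*=\Sh^*_H$ is a Shalika functional.

\textup{(ii)} If $\varphi^{[H]}$ is integrable, then $\Sh^*(\varphi)=\Sh^1(\varphi)$. This applies to discrete representations.

\textup{(iii)} We have $\Sh^*_Q=\ell^G$, where $\ell$ is the tensor product of the forms $\Sh^*$ of the blocks of $\tilde L$.
\end{lem}

\begin{proof}
(i) Equivariance under $n(X)$ follows from \eqref{eq:equiv}. For $x\in H(\A)$ we argue as in \cite{JLR}. Substitute $hx^{-1}$ for $h$ and use the identity defining $\Gamma$. Then $I^T(R(x)\varphi)-I^T(\varphi)$ becomes the sum over $Q\neq H$ and $\mu$ of
\[
e^{\langle\mu,T_Q\rangle}\int_{K_n}\Big(\int_{\mathfrak a_Q^H}\Gamma_Q(X,-H_0(kx^{-1}))e^{\langle\mu,X\rangle}dX\Big)\int_{[L]^1}\Lambda^{T,Q}\varphi_{Q,\mu}(mk)\,dm\,dk .
\]
Each term transforms by a nontrivial character when $T$ is translated by $\mathfrak a_Q^H$. So the sum has constant coefficient zero.

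(ii) A linear combination of exponentials that converges along a generic ray converges to its constant coefficient. This gives the first claim. Langlands' combinatorial lemma gives
\[
\varphi^{[H]}(h)=\sum_Q\sum_{\gamma\in Q(F)\backslash H(F)}\Lambda^{T,Q}\varphi(\gamma h)\,\tau_Q(H_0(\gamma h)-T).
\]
For $\varphi$ discrete, each exponent is real and strictly increasing by (E1). Hence $\varphi$ is regular, and every term is integrable by \eqref{eq:hom} and Proposition \ref{prop:trunc}.

(iii) For $Q_1\subset Q$, split the integral over $\bar\fu_1$ in \eqref{eq:family} along $\bar\fu_1=(\bar\fu_1\cap\fl)\oplus\bar\fu$. The group $L(\A)^1$ preserves the measure on $\bar\fu(\A)$. Hence $I_Q^T=(\ell_T)^G$, where $\ell_T$ is the product of the truncated periods of the blocks. The interchange of integrals is justified by Lemma \ref{lem:root} with values in $L^1([L]^1)$. Now take constant coefficients.
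\end{proof}

\section{Local Shalika periods}

In this section $F$ is a local field of characteristic zero. We recall two results.

\medskip
\noindent\textbf{(L1)} (\cite{JR2,AGJ}.) An irreducible representation of $G_{2n}(F)$ has at most one Shalika functional up to scalars. If $F$ is nonarchimedean and there is a nonzero one, the representation is self-dual.

\medskip
\noindent\textbf{(L2)} (\cite[Section 3]{FJ}, \cite{AGJ}.) Let $\ell\neq0$ be a Shalika functional on an irreducible $\Pi$. Then
\[
L(s+\tfrac12,\Pi\otimes\chi)^{-1}\int_{G_n(F)}\ell(\Pi(\iota(g,1))\phi)\chi(\det g)|g|^s\,dg
\]
extends to an entire family of nonzero continuous linear forms. For unramified data it equals $\ell(\phi)$.

\medskip
Let $w_m\in G_{2m}$ be the permutation matrix that conjugates $\iota(h,h)$ to $\diag(h,h)$ and $n(X)$ to $\bar n(X)=\left(\begin{smallmatrix}1&\\X&1\end{smallmatrix}\right)$. If $P$ has type $(m,m)$, then $Pw_mS$ is open. Let $\pi$ be an irreducible unitary representation of $G_m(F)$, and $\langle\cdot\rangle$ the pairing on $\pi\otimes\pi^\vee$. For $\phi\in\pi[z]\times\pi^\vee[-z]$ put
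\begin{equation}\label{eq:J}
J_\pi(\phi,z)=\int_{M_m(F)}\langle\phi(w_mn(X))\rangle\,\psi(-\tr X)\,dX .
\end{equation}
Matrix coefficients of $\pi$ are bounded, so this converges for $\Re z$ large, and it is a Shalika functional. It is nonzero on sections supported in $Pw_mS$. Part (i) below is related to the formula of \cite{Sa}.

\begin{lem}\label{lem:local}
\textup{(i)} For unramified data with $\langle\phi(1)\rangle=1$,
\[
J_\pi(\phi,z)=\frac{L(2z,\pi,\wedge^2)}{L(1+2z,\pi,\Sym^2)}.
\]

\textup{(ii)} If $\pi$ is generic and $\phi$ is $K$-finite, then \eqref{eq:J} converges absolutely in a neighbourhood of $\Re z\geq\frac12$.
\end{lem}

\begin{proof}
(i) The integral depends only on the zonal spherical function of $\pi$. So we may replace $\pi$ by an unramified principal series $\xi\times\pi'$, with $\xi$ a character. View $\phi$ in $\xi[z]\times\pi'[z]\times\xi^{-1}[-z]\times\pi'^\vee[-z]$. The pairing for $\pi$ is the integral over $K_m$ of the pairing for $\pi'$, and this integral disappears after conjugating $X$.

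Write the blocks of $\bar n(X)$ as $X_{31},X_{32},X_{41},X_{42}$. The integral over $X_{32}$ is the intertwining operator exchanging the two middle factors. It contributes $L(2z,\pi'\otimes\xi)/L(1+2z,\pi'\otimes\xi)$. The integrals over $X_{31}$ and $X_{42}$ are then $J_\xi$ and $J_{\pi'}$. The remaining integrand is supported on integral $X_{41}$, by the proof of Lemma \ref{lem:root}. Since $J_\xi=L(1+2z,\xi^2)^{-1}$, the formula follows by induction.

(ii) The representation $\pi$ is induced from tempered representations twisted by real exponents $\nu_i$ with $|\nu_i|<\frac12$. Apply \cite{CHH} on the Levi subgroup. It shows that the $K$-finite matrix coefficients of $\pi$ are bounded by a multiple of the zonal spherical function with these exponents. Hence \eqref{eq:J} is dominated by a Gindikin--Karpelevich integral, which converges when all $\nu_i+\nu_j+2\Re z$ are positive.
\end{proof}

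\section{Shalika periods of Eisenstein series}

We return to the number field. For discrete $\pi$, define $J_\pi$ by \eqref{eq:J} over $\A$, using the Petersson pairing over $[G_m]^1$. It converges for $\Re z$ large. If the data are unramified outside a finite set $\Sigma$, then
\begin{equation}\label{eq:euler}
J_\pi(\phi,z)=\frac{L^\Sigma(2z,\pi,\wedge^2)}{L^\Sigma(1+2z,\pi,\Sym^2)}\,J_{\pi,\Sigma}(\phi,z),
\end{equation}
where $J_{\pi,\Sigma}$ is the integral over $M_m(F_\Sigma)$.

\begin{lem}
For generic $\lambda$, the series $E(\phi,\lambda)$ and the terms in \textup{(E1)} are regular.
\end{lem}

\begin{proof}
The exponents along $\tilde Q$ are $\mu_j=m_j^{-1}\sum_in_{ij}(\lambda_i+\nu_{ij})$. Suppose that $\mu_j-\mu_{j+1}$ is constant in $\lambda$. Then $n_{ij}/m_j=n_{i,j+1}/m_{j+1}$ for all $i$. Since $\nu_{ij}<\nu_{i,j+1}$ for nonempty pieces, the constant is negative.
\end{proof}

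\begin{prop}\label{prop:pair}
Let $k\geq2$. Then $\Sh^*(E(\phi,\lambda))$ vanishes identically unless $k=2$ and $\pi_2=\pi_1^\vee$. In that case $\Sh^*(E(\phi,(z,-z)))=J_{\pi_1}(\phi,z)$, so $J_{\pi_1}$ is meromorphic.
\end{prop}

\begin{proof}
Suppose that the period is nonzero. Let $v$ be a finite place at which all $\pi_i$ are unramified. For generic $\lambda$ the induced representation at $v$ is irreducible. By Lemma \ref{lem:props}(i) and (L1), its Satake parameters are stable under inversion. Hence for each $i$ there is $i'$ with $\lambda_i+\lambda_{i'}=0$ on all of $V_\pi$. This forces $k=2$, $n_1=n_2$ and $\pi_{2,v}=\pi_{1,v}^\vee$. Strong multiplicity one \cite{JS1,MW} gives $\pi_2=\pi_1^\vee$.

Now let $\Re z$ be large and $\phi=\phi_v\otimes\phi^v$. Suppose first that $\phi_v$ is supported in $Pw_nS$. Then only the open cell contributes to $E(\phi)$ on $S(\A)$, and
\[
E(\phi)^{[H]}(h)=\int_{M_n(\A)}\phi(\diag(h,h)w_nn(X))\psi(-\tr X)\,dX .
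\]
This is integrable on $[H]^1$ by Cauchy--Schwarz, with integral $J_{\pi_1}(\phi,z)$. By Lemma \ref{lem:props}(ii) the identity holds for such $\phi_v$.

For fixed $\phi^v$, the difference of the two sides is a Shalika functional in $\phi_v$. By (L1) it is a multiple of the local integral \eqref{eq:J}. That integral is nonzero on the sections just considered, so the multiple is zero.
\end{proof}

The uncut terms of \eqref{eq:MS} for $E(\phi,\lambda)$ correspond to the ordered partitions $o=(B_1,\dots,B_r)$ of $\{1,\dots,k\}$ with each $\sum_{i\in B_j}n_i$ even. The exponent $\mu_o$ has coordinates
\[
\mu_B=2\sum_{i\in B}n_i\lambda_i\Big/\sum_{i\in B}n_i .
\]
If $w_o$ is the corresponding permutation, the coefficient is
\[
c_o(\phi,\lambda)=\Sh^*_Q\big(E^{\tilde Q}(M(w_o,\lambda)\phi,w_o\lambda)\big).
\]
By Lemma \ref{lem:props} and Proposition \ref{prop:pair}, $c_o$ vanishes unless every $B_j$ is a singleton or a pair of mutually dual representations. In that case
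\begin{equation}\label{eq:co}
c_o(\phi,\lambda)=\Big(\bigotimes_{\{i\}\in o}\Sh^1\otimes\bigotimes_{\{i<j\}\in o}J_{\pi_i}\big(\cdot,\tfrac{\lambda_i-\lambda_j}2\big)\Big)^G(M(w_o,\lambda)\phi).
\end{equation}
For $\Pi\in\XX_n$ we define, away from poles,
\begin{equation}\label{eq:JPi}
J_\Pi=\Big(\bigotimes_{i=1}^a\Sh^1|_{\rho_i}\otimes\bigotimes_{j=1}^bJ_{\pi_j}(\cdot,z_j)\Big)^G.
\end{equation}

Fix $T_1$ inside the positive chamber and put $T=tT_1$. We choose $T_1$ so that distinct exponents have distinct pairings with it, as functions on $V_\pi$ and on each of the finitely many hyperplanes $\mu_B=\mu_{B'}$. Write $\theta_o(\lambda)=\theta_Q(\mu_o)$. Then
\begin{equation}\label{eq:MS2}
I^T(E(\phi,\lambda))=\sum_oc_o(\phi,\lambda)\frac{e^{\langle\mu_o,T\rangle}}{\theta_o(\lambda)}+\mathcal R^T(\phi,\lambda),
\end{equation}
where $\mathcal R^T$ collects the other terms. For each of those, the partial sums $\sum_{j\leq j_0}\sum_in_{ij}\nu_{ij}$ are nonpositive and not all zero. So there is $\delta>0$ such that their exponents satisfy $\Re\langle\mu,T_1\rangle\leq-\delta$ near the imaginary axis.

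\begin{lem}\label{lem:hol}
Near the imaginary axis, the sum over $o$ in \eqref{eq:MS2} and $\mathcal R^T$ are holomorphic. So is $c_o(\cdot,\lambda)\prod(\lambda_i-\lambda_j)$, where the product is over the pairs $\{i,j\}\in o$ with $\pi_i=\pi_j$.
\end{lem}

\begin{proof}
The left side of \eqref{eq:MS2} is holomorphic. The shift $t\mapsto t+1$ acts on the two parts with disjoint sets of eigenvalues. By B\'ezout's identity, each part is obtained from the left side by applying a polynomial in the shift with holomorphic coefficients.

Apply this to $(\pi,\pi^\vee)$. The sum over $o$ is $J_\pi(\phi,z)$ plus at most two terms with at most a simple pole at $z=0$. These terms vanish unless $\Sh^1$ is nonzero on $\pi$, in which case $\pi=\pi^\vee$ by (L1). So $zJ_\pi$ is holomorphic near $i\R$, and $J_\pi$ itself is holomorphic there if $\pi\ne\pi^\vee$. Now use \eqref{eq:co}.
\end{proof}

\section{Distinguished residual spectrum}

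We prove Theorem \ref{thm:2} by the residue method of Jacquet and Rallis \cite{JR1}. Convergence is Lemma \ref{lem:props}(ii), and the case $d=1$ is \cite{JS2}. Let $\sigma$ be a representation of $G_r(\A)$, and let $d\geq2$. Recall that a symplectic $\sigma$ is self-dual.

By \cite{MW}, $\Sp(\sigma,d)$ is spanned by the residues of $E(\phi,\lambda)$ for $\pi=(\sigma,\Sp(\sigma,d-1))$ at the simple pole $\lambda^0=(\frac{d-1}2,-\frac12)$. The continuous form $I^T$ commutes with the residue. A term of \eqref{eq:MS} whose exponent is nonzero at $\lambda^0$ does not contribute to the constant coefficient. So $\Sh^1(\operatorname{Res}E)$ is the residue of the terms whose exponent vanishes at $\lambda^0$.

\subsection*{The case $d=2$}
The only such term has $Q=H$. It is $J_\sigma(\phi,z)$ if $\sigma$ is self-dual, and zero otherwise. By continuity we may take $\phi$ to be $K$-finite. By Lemma \ref{lem:local}(ii), $J_{\sigma,\Sigma}$ is holomorphic at $z=\frac12$. The Euler product $L^\Sigma(2,\sigma,\Sym^2)$ converges absolutely \cite{JS1}. So, by \eqref{eq:euler}, the residue vanishes unless $\sigma$ is symplectic.

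If $\sigma$ is symplectic, take $\phi_\Sigma$ supported near $w_r$ with $J_{\sigma,\Sigma}(\phi,\frac12)\neq0$. Then \eqref{eq:euler} has a pole, and the residue is nonzero.

\subsection*{The case $d\geq3$}
Consider a nonzero term whose exponent vanishes at $\lambda^0$. The representation $\sigma[\lambda_1]$ cannot fill a block by itself, because $\lambda_1^0\ne0$. By Proposition \ref{prop:pair}, $\sigma$ is then self-dual and shares its block with a piece of length one.

At $\lambda^0$ the sequence attached to $\Sp(\sigma,d-1)[\lambda_2]$ is $\frac{1-d}2,\dots,\frac{d-3}2$. So this piece is the first member of the sequence, and the block is the first block. The later blocks have strictly increasing exponents, so there is only one of them.

Thus there is a single term. It has $w=1$ and $\theta_Q(\mu)=\lambda_1-\lambda_2-\frac d2$. With $P'$ of type $(r,r,(d-2)r)$, we get
\begin{equation}\label{eq:res}
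\Sh^1\Big(\operatorname*{Res}_{\lambda_1-\lambda_2=d/2}E(\phi,\lambda)\Big)=\Big(J_\sigma\big(\cdot,\tfrac{d-1}2\big)\otimes\Sh^1|_{\Sp(\sigma,d-2)}\Big)^G(\phi_{P'}).
\end{equation}
Here $J_\sigma$ is holomorphic at $\frac{d-1}2$ by \eqref{eq:MS2}, since the Eisenstein series and the intertwining operator for $(\sigma,\sigma)$ are holomorphic there. By induction, \eqref{eq:res} vanishes unless $\sigma$ is symplectic.

Conversely, let $\sigma$ be symplectic. Consider the linear form $\ell$ on $\sigma\otimes\Sp(\sigma,d-1)$ obtained by taking the constant term, with values in $\sigma\otimes\sigma\otimes\Sp(\sigma,d-2)$, and then applying $\langle\cdot\rangle\otimes\Sh^1$. The constant term has dense image, so $\ell\ne0$ by induction.

Take $\Sigma$ large and $\phi$ unramified outside $\Sigma$. By Lemmas \ref{lem:root} and \ref{lem:local}(i), \eqref{eq:res} is the product of the nonzero number $L^\Sigma(d-1,\sigma,\wedge^2)/L^\Sigma(d,\sigma,\Sym^2)$ and the continuation of
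\[
\int_{K_{n,\Sigma}}\int_{\bar\fu(F_\Sigma)}\int_{M_r(F_\Sigma)}\ell\big(\phi(w_rn(X)n(Y)k)\big)\psi(-\tr X)\,dX\,dY\,dk .
\]
The triples $(X,Y,k)$, taken modulo $Q\cap K_{n,\Sigma}$, parametrize bijectively the graphs of linear maps from an $r$-dimensional subspace of $F_\Sigma^n$ to $F_\Sigma^n$. These graphs form an open subset of the Grassmannian $P\backslash G$. Choose $\phi_\Sigma$ to be a bump section near $w_r$ with $\ell(\phi(w_r))\neq0$. Then the integrand has compact support, and the integral is nonzero. This proves Theorem \ref{thm:2}.

\section{Spectral expansion of the Shalika period}

We prove Theorem \ref{thm:1} for all $f\in\CT_{-N_0}$, since Section 8 needs this generality. Write $c_o(\lambda)=c_o(f_{\pi,\lambda},\lambda)$ and $\mathcal R^T(\lambda)=\mathcal R^T(f_{\pi,\lambda},\lambda)$. By (E2) and Lemma \ref{lem:hol}, these functions are holomorphic near the imaginary axis.

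\begin{lem}\label{lem:bound}
Let $\lambda$ be imaginary. For every $q$ and every derivative $\partial$ in $\lambda$,
\[
|\partial c_o(\lambda)|+e^{\delta t}|\mathcal R^{tT_1}(\lambda)|\ll(1+\Lambda_\pi+\|\lambda\|)^{-q}.
\]
If $f$ is replaced by $R(y)f$, the bound holds with an extra factor $\|y\|^C$, where $C$ is independent of $f$ and $q$.
\end{lem}

\begin{proof}
Write $u(t)=I^{tT_1}(E(f_{\pi,\lambda},\lambda))=\sum_ja_j(\lambda)e^{t\beta_j(\lambda)}$. The $\beta_j$ are distinct affine forms with real coefficients, taken from a finite set independent of $\pi$. Let $D=\prod_{i\neq j}(\beta_i-\beta_j)$, and fix a large $t_0$.

The function $u$ solves $\prod_j(\partial_t-\beta_j)u=0$. Rescale $t$ so that the roots are bounded. By compactness,
\[
|u^{(m)}(t_0)|\ll(1+\|\lambda\|)^m\sup_{[t_0,t_0+1]}|u| .
\]
Moreover,
\[
a_je^{t_0\beta_j}\prod_{i\ne j}(\beta_j-\beta_i)=\prod_{i\neq j}(\partial_t-\beta_i)u(t_0).
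\]
By Proposition \ref{prop:trunc} and (E3), the $Da_j$ are therefore holomorphic on $\Omega_\pi$, with any prescribed polynomial decay.

If $c$ in (E3) is small, every component of $\{D=0\}\cap\Omega_\pi$ meets the imaginary axis. So $c_o$ and $\mathcal R^T$ are holomorphic on all of $\Omega_\pi$. The functions $Dc_o$ and $e^{\delta t}D\mathcal R^T$ have the same kind of decay there.

It remains to divide by $D$. If $g$ is holomorphic on a ball of radius $\epsilon\leq1$ about $\lambda$, then $|g(\lambda)|\ll\epsilon^{-\deg D}\sup|Dg|$. To see this, restrict to a line in a fixed direction on which $D$ has full degree, and apply the maximum principle on a circle at distance $\gg\epsilon$ from the zeros of $D$. We may take $\epsilon$ to be a constant times a fixed negative power of $1+\Lambda_\pi+\|\lambda\|$. Cauchy's estimates now give the bound.

For $R(y)f$ the domain $\Omega_\pi$ is unchanged. The only seminorm used is the one in Proposition \ref{prop:trunc}, and it grows by a fixed power of $\|y\|$.
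\end{proof}

\begin{lem}\label{lem:wall}
If $o'$ is obtained from $o$ by exchanging adjacent blocks $B$ and $B'$, then $c_o=c_{o'}$ on the hyperplane $\mu_B=\mu_{B'}$.
\end{lem}

\begin{proof}
The sum over $o$ in \eqref{eq:MS2} has no residue along this hyperplane. For disjoint $C$ and $C'$, the form $\mu_C-\mu_{C'}$ is proportional to $\mu_B-\mu_{B'}$ only if $\{C,C'\}=\{B,B'\}$. So only partitions in which $B$ and $B'$ are adjacent contribute to the residue. At a generic point of the hyperplane, the exponent determines such a partition up to the exchange of $B$ and $B'$. Hence the residues of the terms $o$ and $o'$ cancel. Since $\theta_o^{-1}$ and $\theta_{o'}^{-1}$ have opposite residues, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $f^0=\int_{A_H}R(a)f\,da$. By Proposition \ref{prop:trunc}, $\Sh(f)=\lim_{t\to\infty}I^{tT_1}(f^0)$. The expansion of $f^0$ is \eqref{eq:Langlands} with the factor $2\pi\delta_0(\bar\mu)$ inserted, where $\bar\mu=\sum n_i\lambda_i/n$ and $\delta_0$ is the Dirac measure on $i\R$. By (E3) we may apply $I^T$ term by term. By Lemma \ref{lem:bound}, the total contribution of the $\mathcal R^T$ tends to zero.

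Fix a generic real $\xi\in V_\pi$. The sum over $o$ in \eqref{eq:MS2} is holomorphic. So in each term we may replace $\theta_o(\lambda)^{-1}$ by the tempered distribution $\lim_{\epsilon\downarrow0}\theta_o(\lambda+\epsilon\xi)^{-1}$.

Put $\zeta_j=\mu_{B_j}-\mu_{B_{j+1}}$. Then $\theta_o=\prod\zeta_j$ and $\langle\mu_o,T\rangle=\sum\zeta_jt_j$, where each $t_j\to+\infty$. As distributions on $i\R$,
\[
\frac{e^{\zeta t_j}}{\zeta+0}=\int_{-\infty}^{t_j}e^{\zeta x}dx\longrightarrow2\pi\delta_0(\zeta),\qquad
\frac{e^{\zeta t_j}}{\zeta-0}=-\int_{t_j}^\infty e^{\zeta x}dx\longrightarrow0 .
\]
Each term is bounded, uniformly in $t$, by a Schwartz seminorm of $c_o$. By Lemma \ref{lem:bound} these bounds are summable over $\pi$.

For each unordered partition exactly one ordering survives, namely the one for which $\mu_B(\xi)$ decreases. The change of variables from $(\zeta_1,\dots,\zeta_{r-1},\bar\mu)$ to $(\mu_B)_B$ preserves the measure. So the partition contributes
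\[
\frac1{k!}\int_{(i\R)^k}c_o(\lambda)\prod_B2\pi\delta_0(\mu_B)\prod_i\frac{|d\lambda_i|}{2\pi}.
\]
By Lemma \ref{lem:wall} we may now put the singletons first. By \eqref{eq:co} and the functional equation of $f_{\pi,\lambda}$, the integrand is then $J_\Pi(f_\Pi)$. The same argument shows that $J_\Pi(f_\Pi)$ is unchanged by permuting the $\rho_i$, by permuting the pairs, and by replacing $(\pi_j,z_j)$ with $(\pi_j^\vee,-z_j)$.

A singleton has $\mu_B=2\lambda_i$ and gives a factor $\frac12$. A pair has $\mu_B=\lambda_i+\lambda_j$ and gives $|dz|/2\pi$. There are $k!/(a!\,b!\,2^b)$ partitions with $a$ singletons and $b$ pairs. This yields the measure $d\Pi$. By Theorem \ref{thm:2} and (E2), only tuples in $\XX_n$ contribute. Absolute convergence follows from Lemma \ref{lem:bound}.

It remains to prove nonvanishing. By Theorem \ref{thm:2} and \eqref{eq:euler}, the tensor product $\ell$ in \eqref{eq:JPi} is nonzero for almost all $(z_j)$. For $\phi$ unramified outside $\Sigma$, Lemma \ref{lem:root} reduces \eqref{eq:indfun} to an integral over the $S(F_\Sigma)$-orbit of the base point of $\tilde Q\backslash G$. This orbit is locally closed, so a bump section near the base point has $\ell^G(\phi)\neq0$.

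For almost all $(z_j)$ the factors of $\Pi$ are pairwise distinct. Then $\phi$ can be recovered from the constant term of $E(\phi,\lambda)$ along $P$. So $E(\cdot,\lambda)$ is injective, and the equivariant map $f\mapsto f_\Pi$ is nonzero. Its image is dense, because $\Pi$ is irreducible.
\end{proof}

Lemma \ref{lem:bound} also gives
\begin{equation}\label{eq:growth}
\sup_{y\in G(\A)}\|y\|^{-C}\int_{\XX_n}|J_\Pi((R(y)f)_\Pi)|\,d\Pi<\infty .
\end{equation}
The left side is a lower semicontinuous seminorm in $f$. It is therefore continuous on the Fr\'echet space of functions in $\CT_{-N_0}$ of a given level.

\section{Global linear periods}

We return to the block coordinates of the introduction. Let $G'=G_p\times G_q$, let $K'=K_p\times K_q$, and let $\mu_s$ be the character of $G'(\A)$ in the definition of $\PP$. Put $\bar f=\int_{K'}\mu_s(\kappa)R(\kappa)f\,d\kappa$. This function is independent of $s$ and has the same period as $f$.

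Fix $r$, and let $P=MU_P$ have type $(k,2r,l)$. For $x\in G_{2r}(\A)$, define
\[
f_s^{(r)}(x)=\int_{[G_k]\times[G_l]}(\delta_P^{-1/2}\bar f_P)(\diag(a,x,b))\,\chi\Big(\frac{\det a}{\det b}\Big)|a|^{s+\frac l2}|b|^{-s-\frac k2}\,da\,db .
\]
Write $g^\circ=\diag(g,1_r)$ for $g\in G_r(\A)$. For $\Pi\in\XX_r$, put
\begin{equation}\label{eq:PPi}
\PP_\Pi(f,\chi,s)=\int_{G_r(\A)}J_\Pi\big((R(g^\circ)f_s^{(r)})_\Pi\big)\chi(\det g)|g|^{s+\frac{k+l}2}dg .
\end{equation}
For $r=0$ this is the number $f_s^{(0)}$.

By construction, $\PP_\Pi$ factors through \eqref{eq:ind}. Without the average over $K'$, it would transform under $(P\cap G')(\A)$ by $\delta_{P\cap G'}\mu_s^{-1}$. Hence it transforms under $G'(\A)$ by $\mu_s^{-1}$.

\subsection{Unfolding}
By a \emph{gauge} we mean a nonnegative function $\Phi$ on $M_r(\A)$ that is bounded, compactly supported at the finite places, and rapidly decreasing at infinity. Given $A$, the integral $\int_{G_r(\A)}\Phi(g)\|g\|^A|g|^\sigma dg$ converges for every gauge once $\sigma$ is large. Indeed, Cramer's rule reduces it to Godement--Jacquet integrals of the trivial representation.

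\begin{lem}\label{lem:unfold}
If $\Re s$ is large, then $f_s^{(r)}$ lies in $\CT_{-N_0}$ and is bounded there on vertical lines. Moreover,
\[
\PP(f,\chi,s)=\sum_r\int_{G_r(\A)}\Sh\big(R(g^\circ)f_s^{(r)}\big)\chi(\det g)|g|^{s+\frac{k+l}2}dg .
\]
\end{lem}

\begin{proof}
We may assume $f=\bar f$. Put $\sigma=\Re s$. A Schwartz function satisfies $|f(g)|\ll e^{-\langle\eta,H_0(g)\rangle}$ for every dominant weight $\eta$ of $G_{p+q}$. Let $m=\diag(a,x,b)$ lie in a Siegel set of $M$. Take $\eta$ to be the character $|a|^\sigma|b|^{-\sigma}$ plus an $M$-dominant weight from a suitable finite set independent of $\sigma$. We obtain, for each $A$ and all $\sigma$ large in terms of $A$,
\begin{equation}\label{eq:est}
|f(um)|\ll|a|^{-\sigma}|b|^\sigma\big(\|a\|_{[G_k]}\|x\|_{[G_{2r}]}\|b\|_{[G_l]}\big)^{-A},\qquad u\in U_P(\A).
\end{equation}
By left $M(F)$-invariance this holds for all $m$. It also holds for the derivatives of $f$. This proves the first claim.

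Expand $f=\sum_\xi f_\xi$ in a Fourier series along the unipotent radical of type $(p,q)$, with $\xi\in M_{q\times p}(F)$. The $G'(F)$-orbits of $\xi$ are classified by the rank $r$. In blocks of sizes $(k,r,r,l)$, take the character of rank $r$ to be $\psi(\tr X_{23})$. Its stabilizer consists of the elements $u\diag(a,h,h,b)$ with $u\in U_P\cap G'$.

Unfold, and use the Iwasawa decomposition of $G'$ with respect to $P\cap G'$. Its Levi subgroup consists of the elements $\diag(a,hg,h,b)$. The integral over $u$ combines with the Fourier coefficient to give the constant term along $P$, followed by the unipotent part of the Shalika period. The formula follows, because
\[
(\delta_P^{1/2}\delta_{P\cap G'}^{-1})(\diag(a,hg,h,b))=|a|^{l/2}|b|^{-k/2}|g|^{(k+l)/2}.
\]

We check absolute convergence. For $h$ in a Siegel set, the Iwasawa coordinates show that
\[
\Big\|\begin{pmatrix}1&X\\&1\end{pmatrix}\diag(h,h)\Big\|_{[G_{2r}]}\gg\|h\|_{[G_r]}^{\epsilon}
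\]
for some $\epsilon>0$. Right translation by $X_{23}$ multiplies $f_\xi(u\diag(a,hg,h,b))$ by $\psi(\tr gX_{23})$. Apply \eqref{eq:est} to $f$ and its derivatives. It bounds this coefficient by
\[
|a|^{-\sigma}|b|^\sigma\big(\|a\|_{[G_k]}\|b\|_{[G_l]}\big)^{-A}\|h\|_{[G_r]}^{-\epsilon A}\,\|g\|^A\Phi(g)
\]
with $\Phi$ a gauge. Choosing first $A$ and then $\sigma$ large makes the unfolded integral absolutely convergent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Insert Theorem \ref{thm:1} in Lemma \ref{lem:unfold}. Right translation of $f_s^{(r)}$ by $\left(\begin{smallmatrix}1&X\\&1\end{smallmatrix}\right)$ multiplies the integrand of \eqref{eq:PPi} by $\psi(\tr gX)$. So \eqref{eq:growth}, applied to $f_s^{(r)}$ and its derivatives, gives
\[
\int_{\XX_r}\big|J_\Pi\big((R(g^\circ)f_s^{(r)})_\Pi\big)\big|\,d\Pi\leq\Phi(g)\|g\|^C
\]
for a gauge $\Phi$, uniformly on vertical lines. Fubini's theorem completes the proof.
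\end{proof}

By equivariance under the centre of $G'(F_\infty)$, multiplying $\PP$ or $\PP_\Pi$ by $s$ amounts to differentiating $f$. So $\int|\PP_\Pi(f,\chi,s)|\,d\Pi$ decreases rapidly on vertical lines in $\Re s>c_0$, and $\PP(f,\chi,s)$ decreases rapidly in every vertical strip.

\subsection{Continuation to the centre}
Let $p=q=n$ and $\Pi\in\XX_n$. Then \eqref{eq:PPi} is the Friedberg--Jacquet integral of $f_\Pi$ for the Shalika functional $J_\Pi$. By (L1), (L2) and the end of Section 7, it has the properties stated before Theorem \ref{thm:4}. The complete $L$-function $L(s+\frac12,\Pi\otimes\chi)$ has finitely many poles. It is entire unless some factor of $\Pi$ is a twist of $\chi^{-1}\circ\det$.

\begin{proof}[Proof of Theorem \ref{thm:4}]
Exchanging $g_1$ and $g_2$ gives
\begin{equation}\label{eq:FE}
\PP(f,\chi,u)=\PP(f',\chi^{-1},-u).
\end{equation}
Let $\Sigma$ be a finite set of places outside which $f$ and $\chi$ are unramified. Only $\Pi$ unramified outside $\Sigma$ occur below. Let $h$ be a spherical Hecke operator away from $\Sigma$, with Satake transform $\hat h$. The function $\Psi_h(u)=\PP(R(h*h_u)f,\chi,u)$ is entire and decreases rapidly in vertical strips.

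If $k=l\geq1$, the Satake parameters of \eqref{eq:ind}, with $u$ in place of $s$, include that of $\chi_v^{-1}[-u-\frac12]$. So $h_u$ kills all terms with $r<n$ in Theorem \ref{thm:3}. It likewise kills those for the right side of \eqref{eq:FE}. Put
\[
A_+(\Pi,u)=\Delta(\Pi,u)\PP_\Pi(f,\chi,u),\qquad A_-(\Pi,u)=\Delta(\Pi,u)\PP_\Pi(f',\chi^{-1},-u).
\]
Then $\Psi_h(u)=\int_{\XX_n}\hat h(\Pi)A_\pm(\Pi,u)\,d\Pi$ for $\pm\Re u>c_0$. For $|\Re s|\ne c$, define
\[
\mathcal C(\Pi,s)=\frac1{2\pi i}\int_{\Re u=c}\frac{A_+(\Pi,u)}{u-s}\,du-\frac1{2\pi i}\int_{\Re u=-c}\frac{A_-(\Pi,u)}{u-s}\,du .
\]
This is integrable over $\XX_n$. By Cauchy's formula,
\begin{equation}\label{eq:cauchy}
\int_{\XX_n}\hat h(\Pi)\,\mathcal C(\Pi,s)\,d\Pi=\begin{cases}\Psi_h(s),&|\Re s|<c,\\0,&|\Re s|>c.\end{cases}
\end{equation}

By the symmetry found in Section 7, outside a null set $\mathcal C(\Pi,s)$ depends only on the isomorphism class of $\Pi$. This class is determined by the Satake parameters outside $\Sigma$ \cite{JS1}. By Stone--Weierstrass, the $\hat h$ are dense in the continuous functions on the compact space of unitary Satake parameters. Apply \eqref{eq:cauchy} to a countable dense set of $s$. It follows that, for almost every $\Pi$, $\mathcal C(\Pi,s)=0$ whenever $|\Re s|>c$.

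The jumps of $\mathcal C$ across the two lines are $A_\pm$. So inside the strip $\mathcal C$ is a common analytic continuation of $A_+$ and $A_-$. Taking $h=1$ in \eqref{eq:cauchy} proves (iii).

We have also shown that $\PP_\Pi(f,\chi,s)=\PP_\Pi(f',\chi^{-1},-s)$, and that $\Delta\,\PP_\Pi$ is bounded in vertical strips. Applied to the derivatives of $f$, this gives rapid decrease. The function $\Delta(\Pi,\cdot)$ is a nonzero Laurent polynomial in $q_v^s$, and $\PP_\Pi$ has finitely many poles. By the maximum principle on small circles around the zeros of $\Delta$, the function $\PP_\Pi$ also decreases rapidly. The residue theorem now gives
\[
\PP_\Pi^\flat(f,\chi,s)=\int_{\Re u=c}\Big(\frac{\PP_\Pi(f,\chi,u)}{u-s}+\frac{\PP_\Pi(f',\chi^{-1},u)}{u+s}\Big)\frac{du}{2\pi i}.
\]
By \eqref{eq:FE}, the same identity holds with the entire function $\PP$ on both sides. Inserting Theorem \ref{thm:3} in it proves (ii), with absolute convergence.

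Finally, let $f$ be $\chi$-regular. For $r<n$, the components of $f_u^{(r)}$ are pairings of $\bar f$ with convergent Eisenstein series whose cuspidal support contains a twist of $\chi^{\pm1}$. So they vanish, and so do those attached to $f'$. If $L(s+\frac12,\Pi\otimes\chi)$ has a pole, then $f_\Pi=0$. Thus (ii) reduces to (i).
\end{proof}

\section{Periods over $\GL_n(E)$}

Let $E/F$ be a quadratic field extension, embedded in $M_2(F)$. Let $H_E=(M_n\otimes E)^\times\subset G_{2n}$, with measures normalized as in Section 2 over $E$. Let $K_E$ be the standard maximal compact subgroup of $G_n(\A_E)$.

Section 3 applies to $H_E$ with the simpler definition $\varphi^{[Q]}=\varphi_{\tilde Q}|_{H_E(\A)}$. Indeed, \eqref{eq:hom} holds because $\delta_{\tilde Q}^{1/2}$ restricts to $\delta_{\tilde Q\cap H_E}$. Lemma \ref{lem:approx} reduces to the estimate for $\varphi_{\tilde Q'}-\varphi_{\tilde Q}$ at the end of its proof. The rest of the section uses only these two facts and the invariance of $\varphi^{[Q]}$. Formula \eqref{eq:indfun} becomes $\ell^G(\phi)=\int_{K_E}\ell(\phi(k))\,dk$.

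We obtain an $H_E(\A)$-invariant regularized period $\PP_E^*$. On discrete representations it is the convergent integral over $[H_E]^1$. Define $J_\Pi^E$ by \eqref{eq:JPi}, with $\PP_E^*$ in place of $\Sh^1$ and $\PP_E^*(E(\cdot,(z,-z)))$ in place of $J_\pi(\cdot,z)$.

\begin{thm}
For every $f\in\CS([G_{2n}])$,
\[
\int_{[H_E]}f(h)\,dh=\sum_{a,b}\frac1{a!\,b!}\sum_{\rho_i,\pi_j}\int_{(i\R)^b}J^E_\Pi(f_\Pi)\prod_j\frac{|dz_j|}{2\pi},
\]
with absolute convergence. The $\rho_i$ are pairwise distinct discrete representations of even degree on which $\PP_E^*$ is nonzero, and the $\pi_j$ are arbitrary discrete representations.
\end{thm}

\begin{proof}
At a finite place, an irreducible representation with a nonzero $H_E$-invariant functional is self-dual. This is \cite{JR2} at split places and \cite{Gu} at the others. Hence the vanishing statement of Proposition \ref{prop:pair} holds, and so does Lemma \ref{lem:hol}. Lemmas \ref{lem:bound} and \ref{lem:wall} and the computation of the limit in Section 7 use no other property of the period.

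The only change is in the coordinates. The determinant on a block of $H_E$ is now measured by $|\cdot|_E$, so $\mu_B=\sum_Bn_i\lambda_i/\sum_Bn_i$. A singleton therefore contributes $1$, and a pair contributes $2|dz|/2\pi$. This gives the stated constants.
\end{proof}

\begin{thebibliography}{MOY}
\bibitem[AGJ]{AGJ} A. Aizenbud, D. Gourevitch, H. Jacquet, \emph{Uniqueness of Shalika functionals: the Archimedean case}, Pacific J. Math. 243 (2009).
\bibitem[A1]{A1} J. Arthur, \emph{A trace formula for reductive groups I}, Duke Math. J. 45 (1978).
\bibitem[A2]{A2} J. Arthur, \emph{The trace formula in invariant form}, Ann. of Math. 114 (1981).
\bibitem[BL]{BL} J. Bernstein, E. Lapid, \emph{On the meromorphic continuation of Eisenstein series}, J. Amer. Math. Soc. 37 (2024).
\bibitem[Bo]{Bo} P. Boisseau, \emph{The fine spectral expansion of the Rankin--Selberg period}, arXiv:2601.02542.
\bibitem[Ch]{Ch} P.-H. Chaudouard, \emph{A spectral expansion for the symmetric space $\GL_n(E)/\GL_n(F)$}, arXiv:2204.06069.
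\bibitem[CL]{CL} P.-H. Chaudouard, H. Li, \emph{Une formule des traces pour les espaces sym\'etriques. Le cas de Guo--Jacquet}, arXiv:2602.06617.
\bibitem[CHH]{CHH} M. Cowling, U. Haagerup, R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem[FJ]{FJ} S. Friedberg, H. Jacquet, \emph{Linear periods}, J. Reine Angew. Math. 443 (1993).
\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis, D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.
\bibitem[GS]{GS} D. Ginzburg, D. Soudry, \emph{Poles of Eisenstein series on general linear groups induced from two Speh representations}, arXiv:2410.23026.
\bibitem[Gu]{Gu} J. Guo, \emph{Uniqueness of generalized Waldspurger model for $\GL(2n)$}, Pacific J. Math. 180 (1997).
\bibitem[JLR]{JLR} H. Jacquet, E. Lapid, J. Rogawski, \emph{Periods of automorphic forms}, J. Amer. Math. Soc. 12 (1999).
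\bibitem[JR1]{JR1} H. Jacquet, S. Rallis, \emph{Symplectic periods}, J. Reine Angew. Math. 423 (1992).
\bibitem[JR2]{JR2} H. Jacquet, S. Rallis, \emph{Uniqueness of linear periods}, Compositio Math. 102 (1996).
\bibitem[JS1]{JS1} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).
\bibitem[JS2]{JS2} H. Jacquet, J. Shalika, \emph{Exterior square $L$-functions}, in: Automorphic forms, Shimura varieties, and $L$-functions II, Academic Press, 1990.
\bibitem[La]{La} E. Lapid, \emph{A remark on Eisenstein series}, in: Eisenstein series and applications, Progr. Math. 258, 2008.
\bibitem[Li]{Li} S. Li, \emph{Bump--Friedberg type periods beyond the cuspidal spectrum}, arXiv:2607.10289.
\bibitem[MaW]{MaW} Z. Mao, C. Wan, \emph{The unit and spherical Hecke fundamental lemmas for the Friedberg--Jacquet comparison}, arXiv:2611.39863.
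\bibitem[Ma]{Ma} N. Matringe, \emph{Shalika periods and parabolic induction for $\GL(n)$ over a non-archimedean local field}, Bull. Lond. Math. Soc. 49 (2017).
\bibitem[MOY]{MOY} N. Matringe, O. Offen, C. Yang, \emph{Intertwining periods, $L$-functions and local-global principles for distinction of automorphic representations}, arXiv:2509.00441.
\bibitem[MW]{MW} C. M{\oe}glin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).
\bibitem[Mu]{Mu} W. M\"uller, \emph{The trace class conjecture in the theory of automorphic forms II}, Geom. Funct. Anal. 8 (1998).
\bibitem[Sa]{Sa} Y. Sakellaridis, \emph{A Casselman--Shalika formula for the Shalika model of $\GL_n$}, Canad. J. Math. 58 (2006).
\bibitem[Ya]{Ya} C. Yang, \emph{Residual spectrum of $\GL_{2n}$ distinguished by $\GL_n\times\GL_n$}, arXiv preprint, 2022.
\bibitem[Zy]{Zy} M. Zydor, \emph{Periods of automorphic forms over reductive subgroups}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
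\end{thebibliography}

\end{document}
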